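\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\G{\mathcal G}
\def\E{\mathcal E}
\def\Vol{\operatorname{Vol}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\Ric{\operatorname{Ric}}
\def\II{\mathrm{II}}
\def\p{\partial}

\begin{document}

\title[The Hawking--Page transition]{Renormalized volume, scalar curvature and the Hawking--Page transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hawking and Page compared the actions of the known Einstein fillings of $S^1_\beta\times S^2$. They found that a hyperbolic metric has the least action when $\beta\ge\pi$, and an AdS--Schwarzschild metric when $\beta\le\pi$. We prove, for every $\beta$, that these metrics minimize the renormalized volume among all orientable asymptotically hyperbolic $4$-manifolds with this conformal infinity and with scalar curvature at least $-12$. No symmetry and no further topological condition is assumed. We also show that they are the only minimizers among Poincar\'e--Einstein metrics. The proof reduces the inequality to the anti-de Sitter Penrose inequality on a minimal hypersurface.
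\end{abstract}

\maketitle

\section{Introduction and statement of results}

We prove the following sharp volume inequality.

\begin{theo}\label{main}
Given $\beta>0$, consider on $S^1_\beta\times\R^3$ the hyperbolic metric
$$b=N^2d\tau^2+N^{-2}dr^2+r^2\sigma,\qquad N=\sqrt{1+r^2},\quad \tau\in\R/\beta\mathbb Z,$$
where $\sigma$ is the unit round metric on $S^2$. Let $(M^4,g)$ be a complete, connected, orientable Riemannian manifold such that
\begin{enumerate}
\item[(i)] the complement of a compact set is identified with $\{r>r_0\}$, and there $e=g-b$ satisfies $|e|+|\nabla e|\le Cr^{-q}$ for some $q>\frac32$;
\item[(ii)] the scalar curvature satisfies $R_g\ge-12$.
\end{enumerate}
Then
\begin{equation}\label{HP}
V(g)\ \ge\ \frac{8\pi}{3}\min_{\rho\ge0}\Big(\frac\beta2(\rho+\rho^3)-\pi\rho^2\Big).
\end{equation}
Here $V(g)\in(-\infty,\infty]$ is the renormalized volume,
\begin{equation}\label{defV}
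V(g)=\lim_{\bar r\to\infty}\Big[\Vol_g(M_{\bar r})-\Vol_b\{r\le\bar r\}+\frac16\int_{r=\bar r}(\dv_be-d\tr_be)(\nu)\,dA_b\Big],
\end{equation}
$M_{\bar r}$ is the region bounded by $\{r=\bar r\}$, and $\nu$ is its outward unit normal.
\end{theo}

\begin{rema}
The number $6V(g)$ is the volume-renormalized mass of Dahl, Kr\"oncke and McCormick \cite{DKM}. For a Poincar\'e--Einstein metric in Fefferman--Graham coordinates, the boundary integral tends to zero and $V$ is the usual renormalized volume. In that case $\frac3{8\pi}V$ is the Euclidean action.
\end{rema}

\begin{rema}
The inequality is sharp for every $\beta$. If $\beta\ge\pi$, its right side is $0=V(b)$. If $\beta\le\pi$, the minimum occurs at the larger root $\rho$ of $\beta(1+3\rho^2)=4\pi\rho$. It is then the renormalized volume (see \cite{BMW}) of the AdS--Schwarzschild metric on $\R^2\times S^2$,
\begin{equation}\label{kottler}
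g_m=\Big(1+r^2-\frac{2m}r\Big)d\tau^2+\Big(1+r^2-\frac{2m}r\Big)^{-1}dr^2+r^2\sigma,
\end{equation}
with $m=\frac12(\rho+\rho^3)$. We call this metric the large black hole.
\end{rema}

For Einstein metrics we also determine the case of equality.

\begin{theo}\label{rigid}
Let $(M^4,g)$ be a connected, orientable, smoothly conformally compact manifold with $\Ric=-3g$ and conformal infinity $(S^1_\beta\times S^2,[d\tau^2+\sigma])$. Then \eqref{HP} holds. Equality holds if and only if either $\beta\ge\pi$ and $g=b$, or $\beta\le\pi$ and $g$ is the large black hole.
\end{theo}

These results have their origin in black hole thermodynamics. Hawking and Page \cite{HP} found a phase transition at $\beta=\pi$ by comparing the actions of $b$ and of the smooth metrics \eqref{kottler}, and Witten \cite{Wi} interpreted it in gauge theory. The argument presupposes that no other filling has smaller action. To our knowledge this had not been proved, even for Einstein fillings. Chang, Yang and Zhang \cite{CYZ} obtained rigidity theorems for such fillings under additional curvature hypotheses. Theorem \ref{main} also gives the conformal form of the positive action principle \cite{GHP} for this boundary metric. For positive action conjectures with a negative cosmological constant, see \cite{CMW}.

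A second source of the problem is volume comparison under a scalar curvature bound. In dimension three, lower bounds for the renormalized volume were proved by Brendle and Chodosh \cite{BC}, in \cite{DKM}, and by McCormick \cite{Mc}. The last paper also explains the relation to Schoen's volume conjecture in higher dimensions. For toroidal infinity, Brendle and Hung \cite{BH} proved a sharp bound for the mass whose extremal metric, like the large black hole, has a contractible circle.

We use two known inequalities for the mass. Let $(\Omega^3,h)$ be complete, connected and orientable, with compact boundary and one end. Suppose that on the end $h$ differs from the hyperbolic metric $b_3=N^{-2}dr^2+r^2\sigma$ by $e=O(r^{-3})$, with three derivatives, and that $N(R_h+6)$ is integrable. The mass is
$$m=\frac1{16\pi}\lim_{\bar r\to\infty}\int_{r=\bar r}\big[N(\dv e-d\tr e)+(\tr e)\,dN-e(\nabla N,\cdot)\big](\nu)\,dA .$$
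Let $H$ be the mean curvature of $\p\Omega$ with respect to the normal pointing into $\Omega$. Define $\mu$ by $\mu(4\pi\rho^2)=\frac12(\rho+\rho^3)$.

\begin{theo}[\cite{CH,OAI}]\label{input}
Suppose $R_h\ge-6$ and $H\le2$.
\begin{enumerate}
\item[(i)] Then $m\ge0$.
\item[(ii)] Suppose also that $\p\Omega\neq\emptyset$, and that a smooth compactly supported function $\kappa$ satisfies $R_h+6\ge2|\nabla\kappa|$ and $H\le\kappa$. Then $m\ge\mu(A)$, where $A$ is the infimum of the areas of surfaces enclosing $\p\Omega$.
\end{enumerate}
\end{theo}

Part (i) is due to Chru\'sciel and Herzlich \cite{CH}, who also show that the mass covector is future timelike when $\p\Omega\ne\emptyset$. Part (ii) is the case $K=-\frac\kappa2h$ of the anti-de Sitter Penrose inequality, the main theorem of the recent preprint \cite{OAI}. Both of our theorems depend on it.

The plan of the proof is as follows. Let $\Lambda(\beta)$ be the infimum of $V$. We cut an almost minimizing $M$ along a minimal hypersurface $B$ asymptotic to two slices $\tau=\pm s$. Doubling the two sides shows that $\Lambda$ is concave, once it is known to be finite. Varying $s$ bounds $\Lambda'$ from below by the mass of a conformal metric on $B$. By Theorem \ref{input}, this gives
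$$\Lambda'\ge\tfrac{8\pi}3\mu(A),$$
where $A$ is the least area of a surface $S$ separating the two ends of $B$. Next we insert a thin slab along $B$. At a cost of $tA/3$ in volume, it creates the scalar curvature of a cone deficit $t$ along $S$. We spend this curvature to lengthen the $\tau$-circle by a factor close to $1+t/2\pi$, and obtain
$$\beta\Lambda'\le\Lambda+\tfrac{2\pi}3A .$$
The two inequalities together give \eqref{HP}.

The second inequality is a one-sided form of the area law for entropy, whose formal derivation also varies a cone angle \cite{LM}. We lengthen the circle by changing the lapse of a foliation while keeping the metrics of its leaves. This way of controlling scalar curvature is due to Bartnik \cite{Ba}; see also Shi--Tam \cite{ST} and Lu--Miao \cite{LuM}. Our foliations come from an elliptic regularization like that in \cite{HI}. Doubling across minimal boundaries was applied to fill-in problems in \cite{MM}. The variation of the renormalized volume of minimally bounded regions was computed for Einstein metrics in \cite{GMT}.

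Section \ref{s2} introduces a conformally invariant action, which handles the smoothing in our constructions. Section \ref{s3} relates volume to mass, and Section \ref{s4} proves that $\Lambda$ is finite and concave. The stretching construction occupies Section \ref{s5}. Both theorems are proved in Section \ref{s6}.

\section{The conformal action}\label{s2}

At infinity, norms and derivatives are taken with respect to the hyperbolic metric. For smooth tensors, $O(r^{-q})$ includes all derivatives. Closed components arising in our constructions have positive volume, and we discard them.

Let $\G_\beta$ be the class of orientable $(M^4,g)$ with finitely many ends, each identified with $\{r>r_0\}\subset S^1_\beta\times\R^3$, such that $g$ is locally Lipschitz, $e\to0$ at infinity, and $|e|+|\nabla e|\in L^2\cap L^\infty$. With several ends, \eqref{defV} is summed over them. We call $g$ \emph{integrable} if $|e|+|\nabla e|\in L^1$, and then omit the boundary term in \eqref{defV}. We call $g$ \emph{standard} if it is smooth and $e$ has compact support.

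Fix a standard metric $g_0$ on $M$. As a distribution,
$$(R_g+12)\,dv_g=(\dv P+p)\,dv_{g_0},$$
where $P$ and $p$ depend smoothly on $g$ and are polynomials of degree one and two in its first derivatives. Since $b$ is Einstein, on the ends
$$P=\dv e-d\tr e+O(|e||\nabla e|),\qquad p=6\Big(\frac{dv_g}{dv_b}-1\Big)+O(|e|^2+|\nabla e|^2).$$
Hence $\E(g,1):=V(g_0)+\int(dv_g-dv_{g_0}-\frac16p\,dv_{g_0})$ converges absolutely. It equals $V(g)-\frac16\int(R_g+12)\,dv_g$ whenever the latter makes sense. For $u\in1+C_c^\infty(M)$, put
$$Q(u)=\int\big(|\nabla u|^2+(u^2-1)^2\big)dv_g,$$
$$\E(g,u)=\E(g,1)-Q(u)-\frac16\int(R_g+12)(u^2-1)\,dv_g,\qquad I(g)=\sup_u\E(g,u).$$
If $R_g\ge-12$, then $I(g)\le V(g)$. If $g$ is integrable, then
\begin{equation}\label{action}
-6\E(g,u)=\lim_{\bar r\to\infty}\Big[\int_{M_{\bar r}}\big(6|\nabla u|^2+R_gu^2+6u^4\big)dv_g+6\Vol_b\{r\le\bar r\}\Big].
\end{equation}
Since $u^2\le1+|u^2-1|$, for any vector field $P$ and function $p$ we have
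\begin{equation}\label{err}
\Big|\int(\dv P+p)(u^2-1)\Big|\le C\big(\|P\|_{2}+\|P\|_{4}+\|p\|_{2}\big)\big(Q^{1/2}+Q^{3/4}\big).
\end{equation}
An error is called \emph{negligible} if it is at most $\delta(1+Q(u))$ for all $u$, where $\delta>0$ can be taken as small as we like.

A smooth metric is in \emph{normal form} if $R_g=-12$ and, on the ends, $g=u^2b$ with $\p_\tau^j(u-1)=O(r^{-4})$ for all $j\ge0$.

\begin{lemm}\label{normal}
For $g\in\G_\beta$ and $\delta>0$, there is a metric $\tilde g$ on $M$ in normal form with $V(\tilde g)\le I(g)+\delta$.
\end{lemm}

\begin{proof}
Cutting off and mollifying gives standard metrics $g_k$, with uniformly bounded derivatives, such that $g_k-g\to0$ uniformly and in $H^1$. Then $P_k\to P$ in $L^2\cap L^4$, $p_k\to p$ in $L^2$, and $\E(g_k,1)\to\E(g,1)$. By \eqref{err}, $\E(g_k,u)-\E(g,u)$ is negligible and $\E(g,u)\le C-\frac12Q(u)$. So $I(g_k)\to I(g)$.

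By \cite{ACF}, there is $u>0$ such that $u^2g_k$ is in normal form. Multiplying the equation $-6\Delta u+R_{g_k}u=-12u^3$ by $u$ and using \eqref{action} gives $V(u^2g_k)=\E(g_k,u)\le I(g_k)$.
\end{proof}

We define $\Lambda(\beta)$ as the infimum of $I$ over one-ended members of $\G_\beta$. By Lemma \ref{normal}, it is also the infimum of $V$ over one-ended metrics in normal form.

We shall glue pieces that are asymptotic to sectors $\{\tau_1\le\tau\le\tau_2\}$. Their noncompact faces will be normal graphs of size $O(r^{-3})$ over slices. In the $C^1$ sense, their metrics will be $b+O(r^{-3})$ within unit distance of these slices and $b+O(r^{-4})$ elsewhere. A diffeomorphism $\mathrm{id}+O(r^{-3})$, supported within unit distance of a slice, carries the face to the slice and its unit normal to that of the slice. This neighborhood has volume growth $r^2$. Therefore the glued metric is an integrable member of some $\G_\beta$, and renormalized volumes add.

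\begin{lemm}\label{glue}
Let $(M,g)$ be glued in this way from finitely many smooth pieces $M_i$, whose faces meet only at right angles. Suppose $g=\omega_i^2g_i$ on $M_i$, where either $\omega_i=1$, or $M_i$ has finite volume and $\omega_i=1+O(r^{-3})$. If $R_{g_i}\ge-12$ and all faces are weakly mean convex for $g_i$, then $I(g)\le\sum_iV(M_i,g_i)$.
\end{lemm}

\begin{proof}
The distribution $R_g\,dv_g$ is the sum of the terms $R\,dv+2H\,dA$ of the pieces. So the integral in \eqref{action} is the sum of
$$\int_{M_i}(6|\nabla u|^2+Ru^2+6u^4)\,dv+2\int_{\p M_i}Hu^2\,dA .$$
This expression is unchanged when $(g,u)$ is replaced by $(g_i,\omega_iu)$, up to a term at $r=\bar r$ that tends to zero. Now use $-12u^2+6u^4\ge-6$.
\end{proof}

\section{Minimal hypersurfaces and the mass}\label{s3}

Throughout this section $(M,g)$ is in normal form.

\begin{lemm}\label{family}
There is an increasing family of locally perimeter minimizing domains $D_s\subset M$, $0<s<\beta/2$. Far out in each end, $D_s$ is the region between two graphs $\tau=\pm s+O(r^{-4})$. The constants depend only on local bounds for $u$ in the ends and on a lower bound for $\min(s,\beta/2-s)$.
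\end{lemm}

\begin{proof}
Take the largest perimeter minimizer among sets that agree with $\{|\tau|<s\}$ for $r>\bar r$. These sets increase with $s$, by submodularity of the perimeter. The boundary $\Sigma$ of each is smooth in $\{r<\bar r\}$, and it meets the convex hypersurface $\{r=\bar r\}$ only along the two slices.

Let $d$ be the hyperbolic sine of the signed $b$-distance to a totally geodesic hyperplane. Then $\nabla_b^2d=d\,b$, so in the ends
\begin{equation}\label{dist}
\Delta_\Sigma d=3d+(1+|d|)\,O(r^{-4}).
\end{equation}
By the maximum principle, $d\le1$ on the part of $\Sigma$ in any distant half-space $\{d>0\}$ that misses the slices. Hence far out $\Sigma$ lies within bounded distance of the slices.

Now take $d=N\sinh(\tau-s)$ and $W=N\cosh(\tau-s)$, and put $\Phi=W^{-3}-W^{-4}$. Since $\nabla_b^2W=Wb$ and $|\nabla W|\le W$, for large $r$ we have
\begin{equation}\label{barrier}
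\Delta_\Sigma\Phi\le3\Phi-4W^{-4}.
\end{equation}
Thus $|d|\le C\Phi$ on the part of $\Sigma$ near $\tau=s$, and likewise near $\tau=-s$. De Giorgi's theorem gives the graphs and their derivative bounds. Let $\bar r\to\infty$ along a subsequence for rational $s$, and take monotone limits for the other $s$.
\end{proof}

Let $v(s)$ be the volume of $D_s$, renormalized by subtracting that of $\{|\tau|<s\}$ for each end. Let $B$ be the union of the noncompact components of $\p D_s$, with induced metric $h=b_3+O(r^{-4})$. Its Jacobi operator is
\begin{equation}\label{jac}
J=\Delta_h+\tfrac12\big(-12-R_h+|\II|^2\big)=\Delta_h-3+O(r^{-4}).
\end{equation}

\begin{prop}\label{law}
The function $v$ is nondecreasing, and for almost every $s$ the following hold.
\begin{enumerate}
\item[(i)] The operator $-J$ has positive spectrum. There are positive functions $\eta=N+O(r^{-3})$ and $\phi=1+O(r^{-3})$ on $B$ with $J\eta=0$ and $J\phi=-3$.
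\item[(ii)] The metric $\hat h=\phi h$ has $R_{\hat h}\ge-6$. The masses $m_i$ of its ends are nonnegative, and
$$v'(s)\ge\frac{8\pi}3\sum_im_i .$$
\end{enumerate}
\end{prop}

\begin{proof}
A graph $\tau=f_s(x)$ has area $\int u^3\sqrt{1+N^2|\nabla f_s|^2}\,dv_{b_3}$. For $s'>s$ close to $s$, the quotient $\xi=(f_{s'}-f_s)/(s'-s)$ is nonnegative and tends to $1$ at infinity. Subtracting the Euler--Lagrange equations gives
$$\Delta\xi+2\langle\nabla\log N,\nabla\xi\rangle+O(r^{-4})*\nabla^2\xi+O(r^{-4})*\nabla\xi+O(r^{-6})\,\xi=0 .$$
This operator sends $N^{-4}-N^{-5}$ to $-5N^{-5}+O(r^{-6})$. The maximum principle on $\{r\ge r_1\}$ therefore gives
\begin{equation}\label{xi}
-Cr^{-4}\le\xi-1\le C\big(1+\sup_{r=r_1}\xi\big)r^{-4}.
\end{equation}
The same holds for the graphs near $\tau=-s$. By the lower bound, $v(s)+Cs$ is locally nondecreasing for some $C$. In particular $v$ is differentiable almost everywhere.

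Let $s$ be a point of differentiability. On compact sets, $D_{s'}\setminus D_s$ then has volume $O(s'-s)$. So $\p D_{s'}$ converges smoothly to $\p D_s$. By Harnack's inequality, its height over $B$, divided by $s'-s$, subconverges to a Jacobi field $\eta\ge0$. By \eqref{xi}, $\eta=N+O(r^{-3})$, so $\eta>0$. Dominated convergence in the ends gives
\begin{equation}\label{vprime}
v'(s)\ge\lim_{\bar r\to\infty}\Big[\int_{B\cap M_{\bar r}}\eta\,dv_h-\sum_i\int_{r\le\bar r}N\,dv_{b_3}\Big].
\end{equation}

The operator $-J$ is nonnegative, with essential spectrum $[4,\infty)$. If $0$ were an eigenvalue on some component, every positive Jacobi field there would be a multiple of the ground state. But $\eta\notin L^2$. So $-J$ is invertible, and we can solve $J(\phi-1)=-3-J1=O(r^{-4})$. The barrier \eqref{barrier} gives $\phi=1+O(r^{-3})$, and the maximum principle gives $\phi>0$.

For any metric $h$ in dimension three,
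\begin{equation}\label{conf}
R_{\phi h}=\phi^{-1}\Big(R_h-\frac{2\Delta_h\phi}\phi+\frac32|\nabla\log\phi|_h^2\Big).
\end{equation}
Together with \eqref{jac}, this yields
$$R_{\hat h}+6=6(1-\phi^{-1})^2+\tfrac32|\nabla\log\phi|_{\hat h}^2+\phi^{-1}|\II|^2 .$$
The right side is nonnegative and $O(r^{-6})$. Cutting off the other ends along large spheres, we get $m_i\ge0$ from Theorem \ref{input}(i).

Since $\hat h-b_3=(\phi-1)b_3+O(r^{-4})$, we have
$$8\pi m_i=\lim\int_{r=\bar r}\big((\phi-1)\p_\nu N-N\p_\nu\phi\big).$$
Green's formula gives
$$3\int_{B\cap M_{\bar r}}\eta=\int_{r=\bar r}(\phi\,\p_\nu\eta-\eta\,\p_\nu\phi)=\sum_i\Big(3\int_{r\le\bar r}N\,dv_{b_3}+8\pi m_i\Big)+o(1).$$
With \eqref{vprime} this proves (ii). Finally, $v'\ge0$ almost everywhere and $v+Cs$ is locally nondecreasing. Hence $v$ is nondecreasing.
\end{proof}

\begin{coro}\label{incomp}
Let $(M,g)\in\G_\beta$. If some class in $H^1(M;\mathbb Z)$ takes the value $\pm1$ on the circle of each end, then $I(g)\ge0$.
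\end{coro}

\begin{proof}
By Lemma \ref{normal}, it suffices to show $V(g)\ge0$ when $g$ is in normal form. The associated $k$-fold cyclic cover has the same number of ends, period $k\beta$, and renormalized volume $kV(g)$. In it, $D_1$ and the complement of $D_{k\beta/2-1}$ have renormalized volume at least $-C$. By Lemma \ref{family}, $C$ does not depend on $k$. Since $v$ is nondecreasing, $kV(g)\ge-2C$ for all large $k$.
\end{proof}

\section{Finiteness and concavity}\label{s4}

Now let $M$ have one end, and let $s$ be as in Proposition \ref{law}. Then $B$ has two ends, with masses $m_\pm$. In this section $C$ denotes a universal constant, except in asymptotic estimates.

\begin{prop}\label{crude}
We have $v(s)\ge-C(m_++m_-)^{2/3}$.
\end{prop}

If $B$ is disconnected, Corollary \ref{incomp} applies to the double of $D_s$, and Lemma \ref{glue} gives $v(s)\ge0$. So we assume that $B$ is connected. We shall attach a region of controlled volume to $D_s$, in such a way that Corollary \ref{incomp} applies after doubling. Areas and volumes in $B$ refer to $\hat h$.

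\subsection{An area bound}
Let $U_+\subset B$ minimize $|\p U|+|U|$ among sets that contain the $+$ end and miss the $-$ end. The volume is truncated at a large radius. Large spheres are barriers, so $U_+$ exists and minimizes under all compact modifications. It is connected. Its boundary is smooth, has mean curvature $H=1$, and has least area among the surfaces in $U_+$ that enclose it. Define $U_-$ in the same way.

\begin{lemm}\label{cmc}
We have $\mu(|\p U_\pm|)\le15\,m_\pm$.
\end{lemm}

\begin{proof}
On $U=U_\pm$, solve $\Delta G=3G$ with $\p_\nu G=G-1$ on $\p U$, where $\nu$ points into $U$, and $G=O(r^{-3})$. Then $0<G<1$. For $c>-1$, put $\psi=1+cG$ and $h_c=\psi\hat h$. By \eqref{conf},
$$R_{h_c}+6\ge6(1-\psi^{-1})^2+\tfrac32|\nabla\log\psi|^2_{h_c},\qquad H_{h_c}=\psi^{-3/2}(2\psi-1-c).$$
The mass $m(c)$ is an affine function of $c$. For $c=-\frac12$ we have $H_{h_c}\le2$, so $m(-\frac12)\ge0$. Hence $m(7)\le15\,m(0)$.

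Take $c=7$. Then $H_{h_c}\le0$ where $\psi\le4$, and $H_{h_c}\le\frac12$ everywhere. Choose a smooth function $\kappa(\psi)$ that is $0$ for $\psi\le2$ and $\frac12$ for $\psi\ge4$, with $0\le\psi\kappa'\le1$. Where $\psi\ge2$, we have $R_{h_c}+6\ge3|\nabla\log\psi|\ge2|\nabla\kappa|$. So Theorem \ref{input}(ii) applies. Since $h_7\ge\hat h$, it gives $m(7)\ge\mu(|\p U|)$.
\end{proof}

\subsection{Proof of Proposition \ref{crude}}
Put $\mathsf a=|\p U_+|+|\p U_-|$, so that $\mathsf a\le C(m_++m_-)^{2/3}$. Consider
$$Z=B\times(-\infty,3],\qquad g_Z=dz^2+\cosh^2z\,\hat h .$$
Then $R_{g_Z}\ge-12$ and $\nabla^2\sinh z=(\sinh z)g_Z$. The floor $\{z=0\}$ is totally geodesic, and the top $\{z=3\}$ is strictly convex. Perimeter in $Z$ does not count the top.

\emph{Step 1: two free boundary hypersurfaces.} Minimize perimeter among sets that, for $r>\bar r$, agree with $\{z>0\}$ over the $+$ end and are empty over the $-$ end. The projection onto $\{z\ge0\}$ is $1$-Lipschitz, so a minimizer $\Omega$ lies in $\{z\ge0\}$. Let $\Sigma$ be its boundary over $\{r\le\bar r\}$, and let $\Sigma'=\Sigma\cap\{z>2\}$. Volumes in $B$ are truncated at $\bar r$.

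Comparison with $U_+\times(0,3]$ gives $|\Sigma|\le|U_+|+C\mathsf a$. By the coarea formula, some slice $U'=\Omega\cap\{z=z_1\}$ with $2<z_1<3$ has $|\p U'|\le\frac18|\Sigma'|$. The projection of $\Sigma$ to $B$ covers $U'$ and has Jacobian at most $\cosh^{-3}z$. So $|U'|\le|\Sigma|-\frac78|\Sigma'|$. By the minimality of $U_+$,
$$|U_+|\le|U'|+|\p U'|\le|\Sigma|-\tfrac34|\Sigma'|,\qquad\text{hence}\qquad|\Sigma'|\le C\mathsf a .$$

Let $\bar r\to\infty$. We obtain a local minimizer $\Omega_+$, whose boundary $\Sigma_+$ is smooth and meets the top orthogonally \cite{Gr}. We use the bounds on $|\p U'|$ and $|\Sigma'|$ and the isoperimetric inequality in the ends. They show that, up to finite volume, $\Omega_+\cap\{z>2\}$ fills the region over the $+$ end and misses the region over the $-$ end. By the density estimates, $\Sigma_+\subset\{z\le\frac52\}$ far out.

There $\Delta_{\Sigma_+}\sinh z=3\sinh z$, and \eqref{barrier} holds with $W=N\cosh z$. Compare $\sinh z$ with $C\Phi+\delta W^{1/2}$ and let $\delta\to0$. This gives $z\le Cr^{-3}$ on $\Sigma_+$. Thus $\Omega_+$ is empty far out over the $-$ end, and $\Sigma_+$ is a graph $z=O(r^{-3})$ over the $+$ end. By the strong maximum principle, $\Sigma_+$ misses the floor.

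Apply the divergence theorem on $\Sigma_+$ to $\zeta(z)\nabla\sinh z$. First take $\zeta=1$ for $z\le2$ and $\zeta(3)=0$, and then take $\zeta\equiv1$. We get
\begin{equation}\label{flux}
|\p\Sigma_+|+\int_{\Sigma_+}\sinh z\le C\mathsf a .
\end{equation}

Construct $\Omega_-$ and $\Sigma_-$ in the same way. We have
\begin{equation}\label{swap}
\operatorname{Per}(E\setminus F)+\operatorname{Per}(F\setminus E)\le\operatorname{Per}(E)+\operatorname{Per}(F),
\end{equation}
so we may assume that $\Omega_+$ and $\Omega_-$ are disjoint. Let $L$ be the closure of $\{z>0\}\setminus(\overline{\Omega_+}\cup\overline{\Omega_-})$. Components of $\Sigma_+$ and $\Sigma_-$ that touch must coincide, and then they do not belong to $\p L$. So $\p L$ consists of the floor, disjoint minimal faces, and a compact part $T$ of the top.

\emph{Step 2: lowering the top.} Remove a thin collar from $T$ to get $T'$, with $|\p T'|+|T\setminus T'|\le C\mathsf a$. Let $K$ have least perimeter among bounded sets with trace $T'$ on the top. Its boundary $\Gamma$ is a smooth compact minimal hypersurface with $\p\Gamma=\p T'$ \cite{HS}. By \eqref{swap} we may assume $K\subset L$. By the maximum principle, $\Gamma$ has no closed component, misses the floor and the faces, and is transverse to the top. As in \eqref{flux}, $\int_\Gamma\sinh z\le C\mathsf a$. Since $\dv(z\p_z)\ge1$ for $z\ge0$,
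$$\Vol(L\setminus K)\le\int_{\Sigma_+\cup\Sigma_-\cup\Gamma}z+3\,|T\setminus T'|\le C\mathsf a .$$

Because $\Gamma$ has no closed component, $J_\Gamma\psi=-1$ is solvable on a slight extension of $\Gamma$. Moving $\Gamma$ by a small multiple of $\psi$ makes it strictly mean convex. The corner of $L\setminus K$ along $\p T'$ is convex, so it can be rounded while keeping $H>0$. We obtain a domain $L'$ with $\Vol(L')\le C\mathsf a$. Its new top is smooth and mean convex, and it meets the faces at right angles.

\emph{Step 3: gluing.} The metric $\phi^{-1}g_Z$ induces $h$ on the floor. Attach $(L',\phi^{-1}g_Z)$ to $D_s$ along $B$. Double the result across the top, and then double across the remaining boundary, which is minimal. This gives a member of $\G_{4s}$. The noncompact component of $\Sigma_+$, doubled across the top, is a properly embedded two-sided hypersurface that meets each end in one slice. By Corollary \ref{incomp} and Lemma \ref{glue},
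$$0\le4\big(v(s)+\Vol(L')\big).$$
This proves Proposition \ref{crude}.\qed

\begin{coro}\label{concave}
The function $\Lambda$ is concave, and $-C\beta^{-2}\le\Lambda(\beta)\le0$.
\end{coro}

\begin{proof}
By Propositions \ref{law} and \ref{crude}, $v'\ge c|v|^{3/2}$ almost everywhere on $\{v<0\}$, with $c>0$ universal. So $|v|^{-1/2}$ increases at rate at least $c/2$ there, and $v(s)\ge-Cs^{-2}$. The complements of the $D_s$ form a family of the same kind. Taking $s=\beta/4$ gives $V(g)\ge-C\beta^{-2}$. Also $\Lambda\le V(b)=0$.

Doubling $D_s$ and its complement, we get from Lemma \ref{glue}
\begin{equation}\label{reflect}
2v(s)\ge\Lambda(4s),\qquad 2\big(V(g)-v(s)\big)\ge\Lambda(2\beta-4s).
\end{equation}
Thus $\Lambda$ is midpoint concave. Being locally bounded, it is concave.
\end{proof}

\section{Stretching along minimal foliations}\label{s5}

\begin{prop}\label{stretch}
For each $\epsilon\in(0,1)$ there is $t_0>0$ with the following property. Let $(M,g)\in\G_\beta$ be one-ended and integrable, with $R_g\ge-12$ as a distribution. Suppose $M$ contains $S\times\D$, where $S$ is a closed surface and $\D\subset\R^2$ is a closed rectangle, such that
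\begin{enumerate}
\item[(i)] $g$ is smooth near $S\times\D$, and the two factors are orthogonal;
\item[(ii)] for each $y\in\D$, the form $d\tau$ extends to a closed form on $M\setminus(S\times\{y\})$;
\item[(iii)] $(R_g+12)\,dv_g\ge2t\,|\D|^{-1}dA_y\,dy$ on $S\times\D$ for some $t\in(0,t_0]$, where $dA_y$ is the area element of $S\times\{y\}$.
\end{enumerate}
Then $\Lambda(\lambda\beta)\le\lambda V(g)$ for $\lambda=e^{(1-\epsilon)t/2\pi}$.
\end{prop}

It is essential that $t_0$ does not depend on $g$. Stretching around a single surface $S\times\{y\}$ would not give this. We therefore stretch by a small amount around each of many such surfaces.

\subsection{Change of lapse}
Let $\nu$ be the unit normal of a foliation of a manifold with metric $G$. The second variation formula and the Gauss equation give, in terms of a local lapse $\varphi$,
$$R_G=R_\Sigma-2\varphi^{-1}\Delta_\Sigma\varphi-|\II|^2-H^2-2\nu(H);$$
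compare \cite{Ba} and \cite[Section 2]{LuM}. For a function $\ell\ge1$, the metric $G'=G+(\ell^2-1)\nu^\flat\otimes\nu^\flat$ has lapse $\ell\varphi$ and volume element $\ell\,dv_G$. Using $\nabla_\nu\nu=-\nabla^\Sigma\log\varphi$, we obtain
\begin{align}
\ell R_{G'}&\ge\ell R_G-2\dv\big(\nabla\ell-2\nu(\ell)\nu\big)-2\nabla^2\ell(\nu,\nu)&&\text{if }H=0,\label{l1}\\
R_{G'}&\ge R_G+(1-\ell^{-2})\big(2\dv(H\nu)-H^2\big)&&\text{if $\ell$ is constant}.\label{l2}
\end{align}
When $H=0$ we also have
\begin{equation}\label{l3}
\dv(\nabla_\nu\nu)=\Ric(\nu,\nu)+|\II|^2 .
\end{equation}

\subsection{The foliations}
Minimal foliations of $M$ need not exist. They do exist after one adds a dimension.

\begin{lemm}\label{fol}
Let $G$ be a smooth $\R^k$-invariant metric on $M\times\R^k$ that is the product of $b$ and the Euclidean metric for $r\ge r_0$. Let $T\Subset\{r<r_0\}$ be a smooth domain with connected complement, outside which $d\tau$ extends to a closed form $\alpha_0$. For every large $\bar r$, there is an $\R^{k+1}$-invariant unit vector field $\nu$ on $((M\setminus T)\times\R^{k+1},G+dz^2)$ such that
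\begin{enumerate}
\item[(i)] $\nu$ is tangent to $\p T\times\R^{k+1}$;
\item[(ii)] for $r\le2\bar r$, $\nu$ is normal to a foliation, with $H=0$ for $r\le\bar r$ and $|H|\le C\bar r^{-3}$, where $C$ does not depend on $\bar r$;
\item[(iii)] $\nu=N^{-1}\p_\tau$ for $r\ge3\bar r$, and on $\{2\bar r\le r\le3\bar r\}$ it is as close to $N^{-1}\p_\tau$ in $C^2$ as we wish.
\end{enumerate}
\end{lemm}

\begin{proof}
For $L>0$ we seek a function $\xi$ on $M_{4\bar r}\setminus T$ such that $\alpha=L\alpha_0+d\xi$ satisfies
$$\dv_G\frac{\alpha}{\sqrt{1+|\alpha|^2}}=0 .$$
We require $\xi=0$ at $r=4\bar r$, and that the normal component of $\alpha$ vanishes on $\p T$.

Testing with $(\xi-c)_+$ gives $\int_{\xi>c}|d\xi|\le C_L|\{\xi>c\}|$, and similarly for $-\xi$. So $\xi$ is bounded, by Stampacchia's lemma. On $\{r>r_0\}$ there are explicit solutions $\pm Lw(r)$, where $w(4\bar r)=0$ and
$$w'=-\frac{k_0\sqrt{L^{-2}+N^{-2}}}{N\sqrt{r^4N^2-k_0^2}},\qquad k_0=r_0^2\sqrt{1+r_0^2}.$$
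Since $w'(r_0)=-\infty$, the maximum principle gives $|\xi|\le Lw$. This bounds the gradient at $r=4\bar r$. The interior and conormal gradient estimates for equations of mean curvature type \cite{Si,Li} now apply. The Leray--Schauder theorem, with parameter $L$, gives a smooth solution.

The equation $dz=\alpha$ defines a foliation by calibrated hypersurfaces, whose normal satisfies (i). For $L\ge5\bar r$ we have $w\le Cr^{-4}$. So on $\{\bar r/2\le r\le3\bar r\}$ a leaf lies within distance $C\bar r^{-3}$ of a helicoid $\tau=z/L+\mathrm{const}$, which is minimal and has bounded geometry. By De Giorgi's theorem, the leaf is a graph $\tau=z/L+\mathrm{const}+\psi$ with $N\psi=O(\bar r^{-3})$. It is also a graph in the $z$-direction, so $L^{-1}+\p_z\psi>0$.

Multiply $\psi$ by a radial function that decreases from $1$ at $\bar r$ to $0$ at $2\bar r$. The last inequality persists, so the $z$-translates still foliate, and (ii) holds. As $L\to\infty$, the normal of the helicoid converges smoothly to $N^{-1}\p_\tau$ on $\{2\bar r\le r\le3\bar r\}$. Interpolating between the two gives (iii).
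\end{proof}

\subsection{Proof of Proposition \ref{stretch}}
Put $\theta=\log\lambda$; we may assume $\lambda^2\le\frac43$. Below, $C$ is universal, $C_g$ may depend on $g$ but not on $n$, and $o(1)$ refers to $n\to\infty$.

As in Lemma \ref{normal}, replace $g$ by a standard metric, without changing it near $S\times\D$. Because $g$ is integrable, $V(g)$ changes by an arbitrarily small amount. The pairing of $(R_g+12)\,dv_g$ with $u^2$ changes by a negligible amount, coming from outside $S\times\D$.

\emph{Step 1: the metrics.} Let $n$ be a large square. Divide $\D$ into $n$ congruent rectangles $\D_j$ similar to $\D$, with centers $y_j$. On $S\times\D_j$, let $d(x,y)$ be the length of $y-y_j$ in the metric $g(x,y_j)$. Choose $\delta_0=c_gn^{-1/2}$ so that the tube $\{d\le\delta_0\}$ lies in $S\times\D_j$. Put $\delta_i=4^{-i}\delta_0$, and let
$$Y_{ij}=\{\delta_i\le d\le4\delta_i\}\subset S\times\D_j .$$
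At scale $\delta_i$, the tube $\{d\le4\delta_i\}$ is smoothly close to a Euclidean one, uniformly in $i$ and $j$. Let $\chi_i$ be a cutoff function at this scale, equal to $0$ where $d\le2\delta_i$ in every tube and to $1$ outside the tubes $\{d\le3\delta_i\}$. Set
$$a=e^{\theta/n}-1,\qquad\ell_i=1+a\chi_i,\qquad\Theta_i=\ell_1\cdots\ell_i .$$

Starting from $G_0=g$, we define invariant metrics $G_i$ on $M\times\R^i$ for $1\le i\le n$. Apply Lemma \ref{fol} to $G_{i-1}$, with $T$ the tube $\{d<\delta_i\}$ in $S\times\D_i$. Call the resulting field $\nu_i$, and put
$$G_i=G_{i-1}+dz_i^2+(\ell_i^2-1)\,\nu_i^\flat\otimes\nu_i^\flat .$$
This is smooth, because $\ell_i=1$ near $T$. Far out, it is the product of $\R^i$ with the model metric of period $(1+a)^i\beta$. Its volume element is $\Theta_i\,dv_g\,dz$. On all the tubes $\{d\le4\delta_i\}$, the metric $G_{i-1}$ is still the product of $g$ and the Euclidean metric. Finally,
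\begin{equation}\label{bilip}
g+|dz|^2\le G_n\le\lambda^2(g+|dz|^2).
\end{equation}

\emph{Step 2: the loss near one tube.} For a function $w\ge0$, let $\langle w\rangle_{ij}$ be the integral over $S\times\{y_j\}$ of the mean of $w$ on the annular fibers of $Y_{ij}$. We claim that
\begin{equation}\label{tube}
\int_{Y_{ij}}w\,\nabla^2\chi_i(\nu_i,\nu_i)\le\big(2\pi\mathbf 1_{i=j}+C_g\delta_i\big)\langle w\rangle_{ij}+\frac C{\delta_i}\int_{Y_{ij}}|\nabla w| .
\end{equation}
We drop the indices. Let $\bar w\ge0$ be the fiber mean of $w$, smoothed by the heat flow of $S$ for time $\delta^2$. Then $\int_S\bar w=\langle w\rangle$, and the Poincar\'e inequality gives
\begin{equation}\label{poin}
\delta^{-1}\int_Y|w-\bar w|+\int_{d\le4\delta}\big(|\nabla\bar w|+\delta|\nabla^2\bar w|\big)\le C\int_Y|\nabla w| .
\end{equation}
Put $\zeta=(1-\chi)\bar w$. We integrate over the tube, with $T$ removed if $i=j$. Since $\dv\nu=0$, equation \eqref{l3} and Lemma \ref{fol}(i) give
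$$\int\nabla^2\zeta(\nu,\nu)=\int\zeta\big(\Ric(\nu,\nu)+|\II|^2\big)-\mathbf 1_{i=j}\int_{\p T}\zeta\,\II_{\p T}(\nu,\nu).$$
The principal curvatures of $\p T$ are at most $\delta^{-1}+C_g$, and its fibers have length at most $2\pi\delta+C_g\delta^2$. So the right side is at least $-(2\pi\mathbf 1_{i=j}+C_g\delta)\langle w\rangle$. Expanding $\nabla^2\zeta$ and using \eqref{poin} proves \eqref{tube}.

\emph{Step 3: summation.} Let $u\in1+C_c^\infty(M)$. At stage $i$ we use the test function $w=u^2\ell_{i+1}\cdots\ell_n$. On $Y_{ij}$ and in the end, it is a constant multiple of $u^2$, with constant at most $\lambda$.

For $r\le\bar r$ we apply \eqref{l1} and \eqref{tube}, together with
$$Ca\delta_i^{-1}\int_{Y_{ij}}|u||\nabla u|\le\int_{Y_{ij}}|\nabla u|^2+Ca^2\langle u^2\rangle_{ij}.$$
For $r\ge\bar r$ we apply \eqref{l2} and Lemma \ref{fol}(iii). The region $\{\bar r\le r\le2\bar r\}$ has volume $O(\bar r^3)$, so $H\to0$ in $L^2\cap L^4$ as $\bar r\to\infty$. By \eqref{err}, the error there is negligible. The sets $Y_{ij}$ have disjoint interiors. Up to a negligible error, we therefore get
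\begin{multline}\label{sum}
\int(R_{G_n}+12)u^2\Theta_n\,dv_g\ \ge\ \int(R_g+12)u^2\Theta_n\,dv_g-\int|\nabla u|^2\\
-\lambda\sum_{i,j}\big(4\pi a\mathbf 1_{i=j}+Ca^2+C_ga\delta_i\big)\langle u^2\rangle_{ij}.
\end{multline}
For fixed $j$, the coefficients in the last line sum to at most $a(4\pi+C\theta+o(1))$.

In each two-dimensional fiber, compare the $L^2$ means of $u$ on consecutive annuli by the Poincar\'e inequality. Then compare the outermost annulus with the whole rectangle. Summing with the Cauchy--Schwarz inequality, we get for all $i\le n$
$$\langle u^2\rangle_{ij}\le\Big(1+\frac\epsilon2+o(1)\Big)\frac n{|\D|}\int_{S\times\D_j}u^2\,dA_y\,dy+\frac{Cn+C_g}\epsilon\int_{S\times\D_j}|\nabla u|^2 .$$
We have $na\to\theta$ and $4\pi\theta(1+\frac\epsilon2)\le2t(1-\frac\epsilon2)$. So if $t\le t_0(\epsilon)$ and $n$ is large, the quantity subtracted in the last line of \eqref{sum} is at most
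$$\frac{2t}{|\D|}\int_{S\times\D}u^2\,dA_y\,dy+\int|\nabla u|^2 .$$
Fix such an $n$. By hypothesis (iii), up to a negligible error,
\begin{equation}\label{good}
\int(R_{G_n}+12)u^2\Theta_n\,dv_g\ge-2\int|\nabla u|^2 .
\end{equation}

\emph{Step 4: return to dimension four.} Let $g'$ be the quotient of $G_n$ by $\R^n$. It is a standard metric of period $\lambda\beta$. Let $\omega$ be the volume density of the orbits. Then $\omega\,dv_{g'}=\Theta_n\,dv_g$, and $\omega=1$ far out. By \eqref{bilip}, $\omega\ge1$. O'Neill's formula gives
$$R_{G_n}\le R_{g'}-4\,\omega^{-1/2}\Delta_{g'}\omega^{1/2}.$$
For $u'=\omega^{1/2}u$, integration by parts yields, for large $\bar r$,
$$\int_{M_{\bar r}}\big(6|\nabla u'|^2+R_{g'}u'^2+6u'^4\big)dv_{g'}\ge\int_{M_{\bar r}}\big(4|\nabla u|_{G_n}^2+R_{G_n}u^2+6u^4\big)\Theta_n\,dv_g .$$
Write $R_{G_n}u^2+6u^4=(R_{G_n}+12)u^2+6(u^2-1)^2-6$. We have $1\le\Theta_n\le\lambda$, and $4|\nabla u|_{G_n}^2\ge3|\nabla u|_g^2$ by \eqref{bilip}. Hence \eqref{action} and \eqref{good} give
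$$6\E(g',u')\le6\lambda V(g)-Q(u)+\delta(1+Q(u)),$$
with $\delta>0$ arbitrarily small. Thus $\Lambda(\lambda\beta)\le I(g')\le\lambda V(g)+\delta$. \qed

\section{Proofs of the main theorems}\label{s6}

\subsection{The inequality}
Let $(M,g)$ be one-ended and in normal form, and let $s$ be as in Proposition \ref{law}. Consider domains $B_+\subset B$ with nonempty compact smooth boundary that contain the $+$ end and miss the $-$ end. Let $A$ be the infimum of the $\hat h$-areas of their boundaries. If $B$ is disconnected, then $A=0$. Otherwise we cut off either end along a large sphere and apply Theorem \ref{input}(ii) with $\kappa=0$. In both cases $m_\pm\ge\mu(A)$, so
\begin{equation}\label{first}
v'(s)\ge\frac{16\pi}3\mu(A).
\end{equation}

\begin{lemm}\label{slab}
Let $0<\epsilon<\frac12$ and $0<t\le t_0(\epsilon)$, and put $\lambda=e^{(1-\epsilon)(1-2\epsilon)t/2\pi}$. Then
$$\Lambda(4\lambda s)\le\lambda\big(2v(s)+tA/3\big).$$
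\end{lemm}

\begin{proof}
Let $S=\p B_+$ be as above, and let $y_1$ be the signed $h$-distance to $S$. For small $\delta$, choose a smooth $\psi\ge0$ supported near $S$, with $\psi\ge\frac1{2\delta}$ where $|y_1|\le\delta$. We can arrange that
$$\int\phi\psi\,dv_h\to\int_S\phi\,dA_h=|S|_{\hat h}\qquad\text{as }\delta\to0 .$$
Solve $JG=-\psi$ with $G=O(r^{-3})$. Then $G\ge0$, and Green's formula gives $3\int G=\int\phi\psi$.

For $c>0$, put $F=tG+c\eta$ and consider the slab $(B\times[0,1],\,h+F^2dz^2)$. Its faces are totally geodesic. By \eqref{jac}, it satisfies
$$(R+12)\,dv\ge-2JF\,dv_h\,dz=2t\psi\,dv_h\,dz .$$
Double $D_s$, inserting this slab along $B$. The result is an integrable member of $\G_{4s+2c}$ with $R\ge-12$. Its renormalized volume is $2v(s)+t\int G+O(c)$.

Proposition \ref{stretch} applies with $\D=[-\delta,\delta]\times[\epsilon,1-\epsilon]$, in the coordinates $(y_1,z)$, and with $(1-2\epsilon)t$ in place of $t$. Its hypothesis (ii) holds because each $S\times\{y\}$ bounds a copy of $B_+$, which meets the end in one slice. Let $c\to0$, using the continuity of $\Lambda$. Then let $\delta\to0$, and take the infimum over $S$.
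\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $V(g)\ge I(g)\ge\Lambda(\beta)$, it suffices to bound $\Lambda$. By Corollary \ref{concave} and continuity, we may assume that $\Lambda$ is differentiable at $\beta$.

For small $\delta>0$, take a metric in normal form with $V\le\Lambda(\beta)+\delta^2$. By \eqref{reflect},
$$2v(\beta/4)\ge\Lambda(\beta),\qquad2v(\beta/4+\delta)\le\Lambda(\beta)+4\delta\Lambda'(\beta)+o(\delta).$$
Since $v$ is nondecreasing, there is $s\in(\beta/4,\beta/4+\delta)$, as in Proposition \ref{law}, such that
$$v'(s)\le2\Lambda'(\beta)+o(1),\qquad2v(s)=\Lambda(\beta)+o(1).$$
In particular $\Lambda'(\beta)\ge0$. Define $A_*\ge0$ by $\Lambda'(\beta)=\frac{8\pi}3\mu(A_*)$. By \eqref{first}, $A\le A_*+o(1)$.

The number $t_0(\epsilon)$ does not depend on the metric. So we may let $\delta\to0$ in Lemma \ref{slab}, and obtain
$$\Lambda(\lambda\beta)\le\lambda\big(\Lambda(\beta)+tA_*/3\big)\qquad\text{for }0<t\le t_0(\epsilon).$$
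Differentiating at $t=0$ and letting $\epsilon\to0$ gives $\beta\Lambda'(\beta)\le\Lambda(\beta)+\frac{2\pi}3A_*$. Therefore
$$\Lambda(\beta)\ge\frac{8\pi}3\Big(\beta\mu(A_*)-\frac{A_*}4\Big).$$
Writing $A_*=4\pi\rho^2$ gives \eqref{HP}.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Theorem \ref{rigid}]
In Fefferman--Graham coordinates \cite{FG}, $g=x^{-2}(dx^2+\gamma_x)$. The family $\gamma_x$ differs from the one for $b$ by $x^3\gamma_3+O(x^4)$, where $\gamma_3$ is trace free and divergence free. So Theorem \ref{main} applies. Suppose that equality holds, so that $V(g)=\Lambda(\beta)$.

Let $\mathcal C\subset S^2$ be a great circle, and let $\Pi$ be the totally geodesic hypersurface of $b$ bounded by $S^1\times\mathcal C$. Repeat the proof of Lemma \ref{family} for $\Pi$. The error in \eqref{dist} is now $O(r^{-3})$, and we use $N^{-5/2}$ in place of $\Phi$. We obtain a minimal hypersurface $\Sigma$ that separates $M$ and is far out a graph of size $O(r^{-5/2})$ over $\Pi$.

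The doubles $g_\pm$ of the two sides belong to $\G_\beta$ and have $R=-12$ as a distribution. The boundary term in \eqref{defV} still tends to zero, so $V(g_+)+V(g_-)=2V(g)$. Hence $\E(g_+,1)=V(g_+)=\Lambda(\beta)$. For a smooth compactly supported symmetric tensor $k$, \eqref{err} gives
$$\Lambda(\beta)\le I(g_++ck)\le\E(g_++ck,1)+O(c^2).$$
So the first variation of $\E(\cdot,1)$ vanishes at $g_+$. Its singular part is a nonzero multiple of $\int_\Sigma\langle\II,k\rangle$. Thus $\Sigma$ is totally geodesic.

By the Codazzi equation, the Weyl tensor vanishes on three vectors tangent to $\Sigma$ and one normal vector. At infinity the Weyl tensor has size $x^3$, and the leading term of its radial electric part is a nonzero multiple of $\gamma_3$. It follows that $\gamma_3(X,\mathbf n)=0$ whenever $X$ is tangent and $\mathbf n$ is normal to $S^1\times\mathcal C$. Since $\mathcal C$ is arbitrary, $\gamma_3=f\,(\sigma-2\,d\tau^2)$ for a function $f$. The divergence condition makes $f$ constant. So $\gamma_3$ is the coefficient of a metric $g_m$ in \eqref{kottler}, for some $m\in\R$. By unique continuation from infinity \cite{Bi}, $g=g_m$ near infinity.

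Einstein metrics are analytic. So the inward normal exponential map of a large level set of $r$ is a local isometry from the whole exterior region of $g_m$ into $M$. The curvature of $M$ is bounded, which excludes $m<0$. If $m>0$, the radial geodesics with a fixed $S^2$-coordinate focus at one point. Their directions there wind around the unit normal circle of the image of the horizon. These geodesics are distinct, so the cone angle of $g_m$ is exactly $2\pi$.

Thus, for $m\ge0$, the map extends to a local isometry from a smooth complete model. It is a covering with one sheet over the end, and hence an isometry. Among these models, equality in \eqref{HP} holds exactly for the ones stated.
\end{proof}

\end{document}
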